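\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Cont}{Cont}

\begin{document}

\title{Chord diagrams, bypass networks, and the homotopy types of spaces of tight contact structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that spaces of tight contact structures in dimension three realise every finite homotopy type. For each finite connected complex $K$, there is a tight contact structure on a closed irreducible 3-manifold whose component in the space of contact structures is weakly equivalent to $K$, and whose group of smoothly trivial contactomorphisms is weakly equivalent to $\Omega K$. None of this topology is visible in the space of plane fields. In particular, every finitely presented group is the kernel of the map from a contact mapping class group to the smooth one. Every finitely presented group is also the full contact mapping class group of a handlebody in standard contact $\R^3$.

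The proof begins with a game in which balls pass bypasses to one another through chord diagrams of three chords. The states of the game form a cube complex, which we identify with a space of contact structures. We then show that any domain with connected convex boundary in a closed tight manifold can be closed up again, in a different way, without changing the homotopy type of its space of contact structures.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{A game of passing bypasses}
\label{sec_game}

We start with a game that can be played without knowing any contact geometry.

Draw a circle $\Gamma$ on the boundary of an oriented ball, and call one side of it positive. An \emph{attaching arc} is an embedded arc meeting $\Gamma$ transversely in three points, two of which are its ends. A small disc around the arc meets $\Gamma$ in three parallel chords; we call this disc a \emph{port}. We can alter $\Gamma$ by turning the chord diagram in a port through $60^\circ$. One direction describes the attachment of a bypass to the outside of the ball. The other describes the removal of a bypass from the inside, and we call it \emph{digging}.

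Exactly one of the two operations leaves $\Gamma$ connected. Following Mathews \cite{Mat}, the arc is \emph{inner} if this operation is digging, and \emph{outer} otherwise. A set of disjoint attaching arcs is \emph{removable} if digging along all of them leaves $\Gamma$ connected.

\begin{defn}[Bypass network]
A \emph{bypass network} is a finite collection of balls, each carrying a circle and finitely many disjoint attaching arcs, together with a pairing of all the arcs. We require that:
\begin{enumerate}
\item paired arcs lie on different balls, and the resulting graph is connected;
\item on each ball, every subset of a removable set is removable.
\end{enumerate}
\end{defn}

Let $J$ be the set of pairs, and call the arcs of the $j$'th pair $j^0$ and $j^1$. Think of each pair as sharing one bypass, its \emph{token}. A ball which does not hold the token is dug along the corresponding arc. The only rule is that all the curves must stay connected.

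\begin{defn}[State complex]
For $x\in[0,1]^J$ and $a\in\{0,1\}$, say that the arc $j^a$ is \emph{dug at $x$} if $x_j\neq a$. The \emph{state complex} $A\subset[0,1]^J$ consists of those $x$ at which the dug arcs on every ball form a removable set.
\end{defn}

This is a union of faces of the cube. When $0<x_j<1$ the token is in transit, and neither ball has it.

For example, section \ref{sec_wheels} gives a ball with three arcs, any two of which are removable, but not all three. Pair up the arcs of two such balls. Each ball must hold at least one token, so $A$ consists of the points of $[0,1]^3$ with some coordinate $0$ and some coordinate $1$. This is a hexagon. With $n$ arcs in place of three, we obtain a sphere of dimension $n-2$. In fact, anything can happen.

\begin{prop}[All complexes are state complexes]
\label{prop_comb}
Every finite connected simplicial complex is homotopy equivalent to the state complex of a bypass network.
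\end{prop}

\subsection{Spaces of contact structures}

Let $(Y,\xi)$ be a compact contact 3-manifold whose boundary is convex or empty. Consider the space of positive, co-oriented contact structures which agree with $\xi$ near $\partial Y$. We write $\Xi(Y,\xi)$, or just $\Xi(Y)$, for the \emph{component} of $\xi$ in this space. Elements of $\Diff(Y)$ and $\Cont(Y,\xi)$ are the identity near $\partial Y$, and $\Diff_0$ denotes the identity component. Throughout, ``equivalence'', ``contractible'' and $\simeq$ are meant in the weak sense. Gray's theorem gives a fibration
\begin{equation}
\label{eqn_gray}
\Cont(Y,\xi)\cap\Diff_0(Y)\longrightarrow\Diff_0(Y)\longrightarrow\Xi(Y,\xi).
\end{equation}
So $\Xi(Y,\xi)$ measures the difference between contact symmetry and smooth symmetry.

Given a vertex $x$ of a state complex, dig the balls as $x$ prescribes, give each its tight contact structure, and glue them along paired ports. We obtain a contact structure on a handlebody $N_x$. The game knows the whole space of contact structures isotopic to this one.

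\begin{thm}[The game is the space]
\label{thm_game}
The handlebody $N_x$ embeds in standard contact $\R^3$, and $\Xi(N_x)$ is equivalent to the component of $x$ in the state complex. The resulting map from this component to the space of plane fields on $N_x$ is null-homotopic.
\end{thm}

To obtain closed manifolds, we cannot just put back the complement of $N_x$ in $S^3$, since that would destroy everything we have built. However, there is always a better way to close up.

\begin{thm}[Closing up]
\label{thm_closing}
Let $N$ be a compact connected domain, with nonempty connected convex boundary, in a closed connected tight contact 3-manifold. Then $N$ lies in a closed tight contact 3-manifold $(M,\xi)$ for which extension by $\xi$ is an equivalence
\[
\Xi(N)\stackrel{\simeq}{\longrightarrow}\Xi(M,\xi).
\]
If $N$ is irreducible, then $M$ is Haken. If, in addition, $N$ is not a handlebody or $\Xi(N)$ is not contractible, then $M$ is not Seifert fibred.
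\end{thm}

Together these give our main theorem.

\begin{thm}[Universality]
\label{thm_main}
Let $K$ be a finite connected simplicial complex.
\begin{enumerate}
\item There is a handlebody $N\subset(\R^3,\xi_{std})$ with convex boundary such that
\[
\Xi(N,\xi_{std})\simeq K,\qquad \Cont(N,\xi_{std})\simeq\Omega K.
\]
\item There is a closed Haken 3-manifold $M$ with a tight contact structure $\xi$ such that
\[
\Xi(M,\xi)\simeq K,\qquad \Cont(M,\xi)\cap\Diff_0(M)\simeq\Omega K.
\]
\end{enumerate}
In both cases, the resulting map from $K$ to the space of plane fields is null-homotopic.
\end{thm}

\begin{cor}[All groups occur]
\label{cor_groups}
Every finitely presented group is isomorphic to $\pi_0\Cont(N,\xi_{std})$ for a handlebody $N\subset\R^3$. It is also isomorphic to
\[
\ker\big(\pi_0\Cont(M,\xi)\longrightarrow\pi_0\Diff(M)\big)
\]
for a closed, irreducible, tight contact 3-manifold $(M,\xi)$.
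\end{cor}

Thus contact mapping class groups need not be residually finite, and may contain finitely presented subgroups with unsolvable word problem. We collect further consequences in section \ref{sec_consequences}.

\subsection{Earlier work}

The \emph{set} of components of the space of tight contact structures is strongly constrained; on a closed atoroidal manifold it is finite \cite{CGH}. The components which have been understood so far are also simple. Eliashberg--Mishachev \cite{EM} proved that $\Xi$ is contractible for the tight ball. Fern\'andez--Mart\'inez-Aguirre--Presas \cite{FMP} extended this to standard handlebodies and made several other computations.

Essential loops of contact structures, and smoothly trivial contactomorphisms which are nontrivial in the contact sense, appear in \cite{GG,Bou,DG,GM}; see \cite{Vog} for the overtwisted case. Fern\'andez--Mu\~noz-Ech\'aniz \cite{FM} found free abelian groups of formally trivial contact mapping classes on connected sums. We know of no earlier published realisation theorem for arbitrary groups or homotopy types.

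Our starting point is Mathews' study \cite{Mat} of the contact category of a disc, a category introduced by Honda (see \cite{HT}). From \cite{Mat} we take the language of inner and outer arcs, and the fact that an invariant cylinder contains no nontrivial bypass. We use this fact to make certain surfaces immovable.

Other ideas are borrowed as follows.
\begin{itemize}
\item Following a surface through successive bypass moves is the method of Colin \cite{Col} and Honda \cite{HonG}. The 1-skeleton of our state complex is Honda's graph of states.
\item Our wheels are a version of the pinwheels of Honda--Kazez--Mati\'c \cite{HKMPin}. Trees are used to recognise tight balls in \cite{KM}.
\item The networks of section \ref{sec_first} imitate constraint logic \cite{HD} and solution graphs of Boolean formulas \cite{GKMP}.
\item Microfibrations and abundant convex surfaces are used to compute spaces of contact structures in \cite{FMP}, and proposition \ref{prop_rigid} is in the same spirit. Our use of ordered families of disjoint surfaces is modelled on \cite{GRW}.
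\end{itemize}

\subsection{Structure of this paper}

Section \ref{sec_first} is combinatorial, and proves proposition \ref{prop_comb}. Section \ref{sec_contact} lists the results we quote, and shows how to cut along a surface that admits no nontrivial bypass. In section \ref{sec_networks} we allow bypasses to cross the ports, and prove theorem \ref{thm_game}. Section \ref{sec_closing} proves theorem \ref{thm_closing}, and does not involve networks. Section \ref{sec_main} assembles the main theorem, and section \ref{sec_further} records its limits.

We take the basic theory of convex surfaces \cite{Gi91,HonI} for granted.

\section{First steps}
\label{sec_first}

\subsection{Wheels and switches}
\label{sec_wheels}

It is easiest to follow the positive region, which is a disc exactly when $\Gamma$ is connected. An attaching arc has a half $\delta_+$ in the positive region and a half $\delta_-$ outside it. Turning the port cuts the positive region along $\delta_+$, creating two new ends. One of these ends is then joined, by a band along $\delta_-$, to the positive region at the far endpoint of $\delta_-$. The direction of turning decides which end is used.

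\begin{defn}[Wheel]
For $k\geq2$, the \emph{wheel} $W_k$ is a ball whose positive region consists of a hub and $k$ spokes, numbered cyclically. Its arc $\delta_i$ crosses spoke $i$ near the hub, runs through the gap between spokes $i$ and $i+1$, and ends on spoke $i+1$ near the tip. The ball is oriented so that digging uses the end further from the hub.
\end{defn}

\begin{defn}[Switch]
A \emph{switch} is obtained from $W_2$ by replacing $\delta_2$ with several parallel copies.
\end{defn}

\begin{lem}[Removable sets]
\label{lem_gadgets}
On a wheel, a set of arcs is removable iff it omits at least one arc. On a switch, a set is removable iff it does not contain both $\delta_1$ and a copy of $\delta_2$.
\end{lem}

\begin{proof}
On a wheel, the outer part of spoke $i$ hangs from the hub if $\delta_i$ is not dug, and from the outer part of spoke $i+1$ if it is. These attachments form a tree unless every arc is dug. In that case the hub is disconnected from the spokes.

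On a switch, the dug copies of $\delta_2$ cut segments off spoke $2$, and each segment hangs from the outer part of spoke $1$. If $\delta_1$ is not dug, we have a tree. If only $\delta_1$ is dug, we again have a tree. If $\delta_1$ and a copy of $\delta_2$ are dug, the hub is disconnected from the tips.
\end{proof}

\subsection{Building a complex}

\begin{proof}[Proof of proposition \ref{prop_comb}]
Let $K$ have vertices $1,\ldots,n$. Replacing $K$ by a path of two edges if necessary, assume it is not a simplex. Call a set of vertices a \emph{non-face} if it is nonempty and spans no simplex. Every non-face has at least two elements, and every vertex lies in a non-face.

Take one switch for each vertex. Take a wheel $W_n$, and pair its $i$'th arc with $\delta_1$ on the $i$'th switch; call the corresponding coordinate $u_i$. For each non-face $\sigma$, take a wheel $W_{|\sigma|}$ and pair its arcs with copies of $\delta_2$, one on each switch $i\in\sigma$; call these coordinates $v_{i,\sigma}$. In each case, the value $0$ means that the switch holds the token.

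By lemma \ref{lem_gadgets}, the state complex is defined by three conditions:
\begin{enumerate}
\item $u_i=1$ for some $i$;
\item for each non-face $\sigma$, $v_{i,\sigma}=1$ for some $i\in\sigma$;
\item $u_iv_{i,\sigma}=0$ whenever $i\in\sigma$.
\end{enumerate}
Increase each $v_{i,\sigma}$ linearly to $v_i=\max_\sigma v_{i,\sigma}$. This preserves the conditions, and defines a deformation retraction.

On its image, use the coordinates $z_i=(1+u_i-v_i)/2\in[0,1]$, which determine $u_i$ and $v_i$ by (3). Condition (1) says that $\max_i z_i=1$. Condition (2) says that $\{i:z_i>0\}$ contains no non-face, and so spans a simplex. Hence $z\mapsto z/\sum_i z_i$ is a homeomorphism onto $K$.
\end{proof}

\section{Contact considerations}
\label{sec_contact}

\subsection{What we quote}

We write $Y|S$ for $Y$ cut along $S$. We round and unround Legendrian corners as in \cite{HonI}, add invariant collars, and change a characteristic foliation to another with the same dividing set. None of these operations affects the homotopy type of $\Xi$.

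A \emph{contact handlebody} is a connected manifold obtained from tight balls by attaching contact 1-handles. Equivalently, it is a standard neighbourhood of a connected Legendrian graph. As a sutured manifold it is a product $\Sigma\times[-1,1]$ with dividing set $\partial\Sigma\times\{0\}$, and it is determined by $\Sigma$.

\begin{itemize}
\item[(C1)] \emph{Balls} \cite{EM,HonG,Mat}. On a ball with convex boundary and connected dividing set, the space of tight contact structures is contractible. A tight ball contains a bypass along an arc iff that arc is inner, and stays tight when a bypass is attached outside along an outer arc. Reversing orientation exchanges inner and outer arcs. In any contact manifold, bypasses on opposite sides of a convex surface, along the same arc, give an overtwisted disc.

\item[(C2)] \emph{Moving a surface} \cite{Col,HonG}. Let $S\subset Y$ be a properly embedded convex surface, closed or with Legendrian boundary. A \emph{copy} of $S$ is an isotopic convex surface, where $\partial S$ may slide through nearby parallel Legendrian curves. Any copy can be reached from $S$ in finitely many steps, each moving one component across a product layer in the complement of the current copy. A tight layer is a succession of bypass attachments. Any overtwisted disc, and any bypass attached to $\partial Y$ away from $\partial S$, misses some copy of $S$.

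\item[(C3)] \emph{Flexibility in families} \cite{Gi91,GM}. The contact structures for which a fixed $S$ is convex form an open set. Up to equivalence, this set fibres over the space of dividing sets on $S$. The fibre is the space of contact structures on $Y|S$ with the corresponding boundary condition. For dividing sets made of arcs with fixed endpoints, the components of the base are contractible. For parallel essential curves on a torus, they are equivalent to $S^1$.

\item[(C4)] \emph{Circle bundles} \cite{Gi01,HonI,HonII}. Let $Q$ be a compact connected oriented surface with boundary. A tight contact structure on $Q\times S^1$ with convex boundary and vertical dividing curves is isotopic, rel boundary, to an $S^1$-invariant one. Its isotopy class determines, and is determined by, the dividing set on $Q$ up to isotopy rel boundary. Also, a tight $T^2\times I$ with different boundary slopes contains, for either of those slopes, a boundary-parallel convex torus with exactly two dividing curves of that slope.

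\item[(C5)] \emph{Handles} \cite[theorem 1.1]{HKM09}. From a compact connected contact manifold with convex boundary, one can remove a standard neighbourhood of a Legendrian graph, ending on the dividing set, so as to leave a contact handlebody.
\end{itemize}

We also need three topological results.

\begin{itemize}
\item[(T1)] \cite[theorem A.3.1]{Lur}. Let $\sigma\mapsto O_\sigma$ be an order-reversing map from a poset to the open subsets of a space $Z$. Suppose that for each $z$, the poset $\{\sigma:z\in O_\sigma\}$ has contractible nerve. Then $\operatorname{hocolim}O_\sigma\to Z$ is an equivalence.

\item[(T2)] \cite[lemma 2.2]{Wei}. A Serre microfibration with contractible fibres is an equivalence. The restriction of a fibration to an open subset of its total space is a microfibration.

\item[(T3)] \cite{Ha76,Ha83,Iv}. For a handlebody, $\Diff$ is contractible. For a closed Haken manifold which is not Seifert fibred, $\Diff_0$ is contractible. The space of product collars of a boundary torus, regarded as submanifolds, is contractible.
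\end{itemize}

We will mostly use (T1) in the following form.

\begin{lem}[Directed covers]
\label{lem_directed}
Let $\mathcal G$ be a directed poset, and let $O_s$, $s\in\mathcal G$, be open subsets of $Z$. Suppose that $\{s:z\in O_s\}$ is cofinal for every $z\in Z$. For a nonempty finite chain $\sigma$, put $O_\sigma=\bigcap_{s\in\sigma}O_s$. If $O_\sigma\to O_s$ is an equivalence whenever $s\in\sigma$, then each $O_s\to Z$ is an equivalence.
\end{lem}

\begin{proof}
The chains $\sigma$ with $z\in O_\sigma$ form the barycentric subdivision of a directed poset. So (T1) gives $Z\simeq\operatorname{hocolim}O_\sigma$. All maps in this diagram are equivalences, and its indexing poset has contractible nerve.
\end{proof}

\subsection{Invariant layers}

Call a dividing set on a compact connected surface $S$ \emph{polygonal} if it is a nonempty union of arcs which cut $S$ into discs. An attaching arc is then \emph{trivial} if one of its halves has both ends on the same dividing arc. A bypass along a trivial arc either creates a contractible dividing curve, or gives a layer isotopic to an invariant one \cite{HonG}. In a tight manifold, only the second can happen.

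\begin{lem}[Nothing happens in an invariant layer]
\label{lem_layer}
Suppose $S$ has a polygonal dividing set. Then the $I$-invariant $S\times I$ is a contact handlebody, and contains no bypass along a nontrivial arc of $S\times\partial I$.
\end{lem}

\begin{proof}
The layer is tight by Giroux's criterion. Choose dividing arcs which cut $S$ into a single disc, and push them slightly into the positive region. For each resulting arc $a$, the curve $\partial(a\times I)$ meets the dividing set of $\partial(S\times I)$ twice, once on each vertical side. Hence discs with one chord cut $S\times I$ into a tight ball. This is the first claim.

When $S$ is a disc, the second claim is \cite[section 3.3.3]{Mat}. In general, lift the supposed bypass to $\widetilde S\times I$. It lies in $D\times I$ for a large disc $D\subset\widetilde S$, whose boundary we may take to be Legendrian. The lifted attaching arc meets three different chords of $D$, contradicting the case of a disc.
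\end{proof}

\subsection{Rigid surfaces}
\label{sec_rigid}

\begin{defn}[Rigid surface]
A properly embedded convex surface $S\subset(Y,\xi)$, with Legendrian boundary and polygonal dividing set, is \emph{rigid} if $Y|S$ is tight and contains no bypass along a nontrivial arc on either side of $S$.
\end{defn}

To compare copies of a surface $S$, fix a $\xi$-invariant neighbourhood $S\times[0,1]$ with $\partial S\times[0,1]\subset\partial Y$. A \emph{graph} will mean the graph of a function $S\to(0,1)$ which is constant near $\partial S$. Order graphs by strict pointwise inequality. This is a directed poset. For any $\eta\in\Xi(Y,\xi)$, there are $\eta$-convex graphs arbitrarily close to any level $S\times\{t\}$.

\begin{prop}[Cutting along a rigid surface]
\label{prop_rigid}
Let $S\subset(Y,\xi)$ be rigid.
\begin{enumerate}
\item The structure $\xi$ is tight.
\item If $Y$ contains a bypass along an arc of $\partial Y-\partial S$, then so does $Y|S$.
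\item The gluing map $\Xi(Y|S)\to\Xi(Y)$ is an equivalence.
\end{enumerate}
\end{prop}

\begin{proof}
A product layer attached to $S$ inside $Y|S$ is a succession of trivial bypasses, so it is isotopic to an invariant layer. Moving $S$ across it does not change the cut-open contact manifold. By (C2) and induction, every copy of $S$ is rigid and has the same cut-open manifold. The last sentence of (C2) now gives (1) and (2).

For (3), suppose first that $\Xi(S\times I)$ is contractible for the invariant structure. For a graph $s$, let $O_s\subset\Xi(Y,\xi)$ consist of the structures for which $s$ is convex. Consider a chain $\sigma$ of $p+1$ graphs, and $\eta\in O_\sigma$. Since $\eta$ is isotopic to $\xi$, the previous paragraph shows that the $p$ layers between the graphs are isotopic to invariant layers. By (C3),
\[
O_\sigma\simeq\coprod_\zeta\ \Xi(Y|S,\zeta)\times\Xi(S\times I)^p.
\]
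Here $\zeta$ runs over the classes on $Y|S$ which glue up to the class of $\xi$; this set does not depend on $\sigma$.

The inclusion $O_\sigma\to O_s$ attaches the $p$ layers to the two sides of $Y|S$. As $\Xi(S\times I)$ is contractible, it is homotopic to the addition of invariant collars, and so is an equivalence. Lemma \ref{lem_directed} gives $O_s\simeq\Xi(Y,\xi)$. In particular $O_s$ is connected, so there is only one $\zeta$, and (3) follows.

When $S$ is a disc, our supposition holds by (C1). So (3) holds for discs. A disc with one chord in a tight manifold is rigid, having no nontrivial arcs at all. By lemma \ref{lem_layer}, such discs cut any invariant polygonal layer into a ball. Hence $\Xi(S\times I)$ is always contractible, and (3) holds in general.
\end{proof}

\begin{cor}[Some contractible spaces]
\label{cor_contractible}
Attaching contact 0- and 1-handles to a tight manifold preserves tightness and the homotopy type of $\Xi$. The space $\Xi$ is contractible for a contact handlebody. It is also contractible for the $S^1$-invariant structure on $S\times S^1$ given by a polygonal dividing set, and this structure is tight.
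\end{cor}

\begin{proof}
For the first two claims, cut along co-cores. For the last, $S\times\{pt\}$ is rigid by lemma \ref{lem_layer}, and cutting along it gives a contact handlebody.
\end{proof}

\section{The handlebody of a network}
\label{sec_networks}

Fix a bypass network and a vertex $x$ of its state complex. Let $A_x$ be the component of $x$, and write $(N,\xi)=N_x$. To form $N$, we make the boundary of each port a Legendrian corner, and identify paired ports so that their chord diagrams and co-orientations match. The ports become convex discs $D_j\subset N$.

A port has two diagrams of interest, according to which ball holds its token. We say that it has \emph{type $a$} if the token is held by the ball carrying $j^a$.

\subsection{Only tokens move}

\begin{lem}[Copies of the ports]
\label{lem_moves}
The structure $\xi$ is tight. In any copy of $\bigcup_jD_j$, each disc has type $0$ or $1$, and the types form a vertex of $A_x$. Every vertex of $A_x$ occurs. Across a product layer, the type of a disc can change in only one direction: the ball losing the layer cannot gain the token.
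\end{lem}

\begin{proof}
Suppose that a copy cuts $N$ into the tight balls described by a vertex of $A_x$. A diagram of three parallel chords has just one nontrivial attaching arc, up to isotopy. So there are two possible nontrivial moves of $D_j$, one into each adjacent ball.

Consider the ball without the token. Attaching a bypass outside along this arc undoes the digging. The result has connected dividing set, because subsets of removable sets are removable. Hence the arc is outer. There is no move into this ball, and the ball stays tight if it receives the token.

In the ball with the token, the bypass exists iff the dug arcs remain removable when this arc is added. That is precisely the condition for the edge in direction $j$ to lie in the state complex. Moving $D_j$ across the bypass takes us to the other end of this edge.

All the claims now follow from (C2).
\end{proof}

\subsection{From faces to families}

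\begin{prop}
\label{prop_cube}
$\Xi(N,\xi)\simeq A_x$.
\end{prop}

\begin{proof}
Choose disjoint neighbourhoods $D_j\times[0,1]$, and consider graphs in them as in section \ref{sec_rigid}. By lemma \ref{lem_moves}, for every $\eta\in\Xi(N,\xi)$, each $\eta$-convex graph has type $0$ or $1$. We orient the intervals so that the type is non-decreasing as the graph rises.

A face of the cube is a product $c=\prod_jc_j$, where each $c_j$ is $\{0\}$, $\{1\}$ or $[0,1]$. Let $V_c$ consist of those $\eta\in\Xi(N,\xi)$ such that, for every $j$ and every $a\in c_j\cap\{0,1\}$, there is an $\eta$-convex graph of type $a$ in $D_j\times(0,1)$. These sets are open, and shrink as $c$ grows. For a given $\eta$, the faces with $\eta\in V_c$ are all the faces of a single cube. So by (T1),
\[
\Xi(N,\xi)\simeq\operatorname{hocolim}_c V_c.
\]
It suffices to show that $V_c$ is empty when $c\not\subset A_x$, and contractible when $c\subset A_x$. The homotopy colimit is then the nerve of the face poset of $A_x$.

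A \emph{system} for $c$ consists of one graph labelled $a$ in $D_j\times(0,1)$, for each $j$ and each $a\in c_j\cap\{0,1\}$. Where there are two, the graph labelled $0$ must lie below the graph labelled $1$. Write $s<s'$ if, in passing from $s$ to $s'$, all graphs labelled $0$ move strictly down, and all graphs labelled $1$ move strictly up. Systems form a directed poset. Let $O_s\subset V_c$ be the set of structures for which each graph of $s$ is convex, with type equal to its label.

Every convex graph below one of type $0$ has type $0$, and every convex graph above one of type $1$ has type $1$. So each $\eta\in V_c$ lies in $O_s$ for a cofinal set of systems $s$.

Now cut $N$ along the graphs of a chain $\sigma$ of systems, with the diagrams prescribed by their labels. The pieces are balls of three kinds:
\begin{itemize}
\item layers with the same diagram at both ends;
\item one layer from type $0$ to type $1$, for each $j$ with $c_j=[0,1]$;
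\item the balls of the network, dug as at an interior point of $c$.
\end{itemize}
The first two kinds have connected dividing set.

If $V_c$ is nonempty, then so is some $O_s$. By tightness, pieces of the third kind also have connected dividing set. Hence $c$ lies in the state complex, and by lemma \ref{lem_moves} it lies in $A_x$.

Conversely, suppose $c\subset A_x$. By (C1) and (C3), the contact structures which induce the prescribed diagrams on $\sigma$, and are tight on each piece, form a contractible space. Give each token in transit to one of its two balls. This shows that all these structures are isotopic to the structure of a vertex of $c$, and hence to $\xi$. So this contractible space is exactly $O_\sigma$. By lemma \ref{lem_directed}, $V_c$ is contractible.
\end{proof}

\subsection{Putting a network in $\R^3$}

\begin{lem}[A collar makes the network standard]
\label{lem_embed}
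There is a contact embedding of $N$ in the interior of a contact handlebody $H$, such that $\overline{H-N}$ is diffeomorphic to $\partial N\times I$.
\end{lem}

\begin{proof}
Take each ball $B$ of the network separately, dug as at $x$. On each port where $B$ holds the token, attach an invariant layer outside $B$. On each other port, attach the missing bypass layer. The result is a tight ball, which we embed in its own copy of the tight $S^3$.

Consider paired ports $D,D'$, carrying an invariant layer $L$ and a bypass layer $L'$ respectively. On each of the spheres $\partial L,\partial L'$, three parallel chords are completed to a single circle. Of the five chord diagrams with three chords, exactly two do this. They are mirror images, and are distinguished by whether the nontrivial arc in the port is inner or outer. That arc is outer on $L$, by lemma \ref{lem_layer}, and inner on $L'$. Therefore the orientation-reversing gluing map $D\to D'$ extends to a diffeomorphism $\partial L\to\partial L'$ which matches dividing sets.

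Remove the interiors of all the layers, and glue the resulting spheres in pairs by these diffeomorphisms, using flexibility to match foliations. We obtain a closed contact manifold containing $N$.

In each $S^3$, the complement of $B$ and its layers is a ball, meeting each of the boundary spheres in a disc. In this ball, choose a smoothly unknotted Legendrian tree joining a central vertex to a point of the dividing set in each of these discs. Arrange that the endpoints match under gluing. The trees then form a Legendrian graph, of which the complement of $N$ is a regular neighbourhood.

Let $H$ be the exterior of a small standard neighbourhood of this graph. Then $\overline{H-N}$ is a collar. Each gluing sphere meets $H$ in a disc with one chord, and these discs cut $H$ into balls lying in tight 3-spheres. So $H$ is a contact handlebody.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm_game}]
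A contact handlebody embeds in $\R^3$ as a neighbourhood of a Legendrian graph. So lemma \ref{lem_embed} gives the embedding, and proposition \ref{prop_cube} gives the homotopy type.

Write $\Pi$ for the space of plane fields fixed near the boundary. Since $\overline{H-N}$ is a collar, extension $\Pi(N)\to\Pi(H)$ is an equivalence. The composition $\Xi(N)\to\Pi(N)\to\Pi(H)$ factors through $\Xi(H)$, which is contractible by corollary \ref{cor_contractible}. Hence $A_x\to\Pi(N)$ is null-homotopic.
\end{proof}

\section{Closing up}
\label{sec_closing}

We close up in two stages. First we glue the boundary to itself along a rigid surface, leaving only tori. Then we cap off the tori.

A bypass on a convex torus will be called \emph{unfolding} if its attaching arc meets three different dividing curves.

\subsection{Rigidity from a mirror}

An invariant layer contains none of the nontrivial bypasses along its top and bottom. The idea is that it therefore contains bypasses along all the mirror images of these arcs. In a tight manifold, this forbids bypasses along the mirror images on the other side.

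\begin{prop}[Reduction to torus boundary]
\label{prop_mirror}
Let $N$ be as in theorem \ref{thm_closing}. Then $N$ lies in a compact tight contact manifold $X$ such that:
\begin{enumerate}
\item $\Xi(N)\to\Xi(X)$ is an equivalence;
\item $\partial X$ consists of convex tori, on each of which the number of dividing curves is a positive multiple of $8$;
\item $X$ contains no unfolding bypass along its boundary.
\end{enumerate}
\end{prop}

\begin{proof}
Let $M_0$ be the closed tight manifold containing $N$. Apply (C5) to the complement of $N$. We obtain $M_0=N^+\cup V$, where $N^+$ is obtained from $N$ by attaching contact 0- and 1-handles, and $V$ is a contact handlebody. Adding cancelling pairs of handles, we may assume that $V$ has genus at least two. By corollary \ref{cor_contractible}, $\Xi(N)\simeq\Xi(N^+)$.

Write $V=\Sigma\times[-1,1]$ as a sutured manifold, and let $r$ be reflection in the second factor. It reverses orientation, preserves the dividing set, and exchanges the positive and negative regions.

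There is a second description of $V$. Let $S$ be a surface diffeomorphic to $\Sigma$, presented as a disc with bands, and draw eight parallel dividing arcs across each band. The invariant layer $S\times I$ is a standard neighbourhood of a Legendrian realisation of the spine of $S$, and the ribbon of this spine is again $\Sigma$. So we may identify $V$ with $S\times I$.

\emph{Claim: if $\delta$ is a nontrivial attaching arc in $S\times\partial I$, then $N^+$ contains no bypass along $r(\delta)$.}

The arc $\delta$ meets at most three dividing arcs. So we can choose a cross-section of each band, parallel to its dividing arcs, which misses $\delta$. As in lemma \ref{lem_layer}, the corresponding discs have one chord each. They cut $V$ into a tight ball $B$ with $\delta\subset\partial B$. By the same lemma there is no bypass along $\delta$, so $\delta$ is outer on $B$.

The images of these discs under $r$ also meet the dividing set twice each. Making them convex, we see that $r(B)$ is a tight ball, and that as a sutured ball it is the mirror image of $B$. So $r(\delta)$ is inner on $r(B)$, and $V$ contains a bypass along $r(\delta)$. A bypass in $N^+$ along the same arc would make $M_0$ overtwisted. This proves the claim.

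Since $\partial N^+=-\partial V$, the map $r$ identifies $\partial(S\times I)$ with $\partial N^+$, preserving orientations, dividing sets and signs. Use it to give $N^+$ corners. The boundary of $N^+$ now consists of two faces $P_0,P_1$, each identified with $S$ and its dividing set, and annuli $\partial S\times I$ with vertical dividing arcs.

Let $X$ be obtained by gluing $P_0$ to $P_1$ by the identity of $S$, and let $P\subset X$ be their common image. By the claim, $P$ is rigid. Proposition \ref{prop_rigid} shows that $X$ is tight, and gives (1).

The boundary of $X$ is $\partial S\times S^1$, with one vertical dividing curve for each endpoint of a dividing arc. Each passage of $\partial S$ along a band contributes eight endpoints. This gives (2).

Finally, suppose $X$ contains an unfolding bypass. We may slide its attaching arc to a horizontal segment disjoint from $\partial P$. By proposition \ref{prop_rigid}(2), there is such a bypass in $N^+$. After rounding corners, the arc slides into $P_1$, where it runs beside the boundary past three consecutive endpoints. No dividing arc of $S$ joins consecutive endpoints, so this attaching arc is nontrivial. This contradicts the claim, and proves (3).
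\end{proof}

\subsection{Capping a torus}

A closed torus is never rigid in the above sense, because it can always be folded to create more dividing curves. We will choose a cap for which the space of ways to undo any folding is contractible.

Let $2k$ be a positive multiple of $8$. Let $Q$ be a torus with one boundary component. Give it a polygonal dividing set of $k$ essential arcs, in two non-parallel families of $k/2$ parallel arcs. Since $k/2$ is even, the regions can be given alternating signs. The \emph{cap} $R$ is $Q\times S^1$ with the corresponding invariant contact structure.

\begin{prop}[Capping]
\label{prop_cap}
Let $X$ be compact and tight with convex boundary. Let $T\subset\partial X$ be a torus with $2k$ dividing curves, along which there is no unfolding bypass. Put $Y=X\cup_TR$, matching dividing sets. Then $Y$ is tight, and $\Xi(X)\to\Xi(Y)$ is an equivalence. If $Y$ contains a bypass along an arc of $\partial Y$, then so does $X$.
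\end{prop}

The proof occupies the rest of this subsection.

\subsubsection{All copies of the torus}

A \emph{folded cap} $R'$ is an invariant structure on $Q\times S^1$ whose dividing set consists of our $k$ essential arcs and any number of boundary-parallel arcs.

There is a boundary-parallel circle $\kappa\subset Q$ meeting this dividing set in $2k$ points, and no such circle meets it in fewer. Moreover, $\kappa$ is unique up to isotopy through circles transverse to the dividing set. Cutting along $\kappa\times S^1$ gives
\[
R'=d\cup R,
\]
where $d$ is an invariant structure over an annulus. The dividing sets of $R'$, $d$ and $R$ are all polygonal. By corollary \ref{cor_contractible}, all three are tight and have contractible $\Xi$.

\begin{lem}[Tori in a folded cap]
\label{lem_folded}
Suppose that $\eta\in\Xi(R')$, and that $\kappa\times S^1$ is $\eta$-convex. Then $\eta$ is homotopic, through such structures, to an invariant structure whose dividing set is isotopic rel boundary to that of $R'$.
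\end{lem}

\begin{proof}
If the dividing curves on $\kappa\times S^1$ are vertical, apply (C4) to the two sides, and then to their union.

Otherwise, by (C4), there is a boundary-parallel convex torus with two vertical dividing curves. Apply the same argument to that torus. It shows that the dividing set of $R'$ can be isotoped to meet $\kappa$ in two points, which is impossible.
\end{proof}

\begin{lem}[Tori in $Y$]
\label{lem_alltori}
Every copy of $T$ cuts $Y$ into a manifold $X'$ and a folded cap $d\cup R$, where $X'\cup d$ is contactomorphic to $X$ rel $\partial Y$.
\end{lem}

\begin{proof}
The statement holds for $T$. By (C2), it suffices to pass from a copy $T'$ for which it holds to a copy $T''$ across a product layer $\lambda$.

Suppose $\lambda$ lies in the folded cap. By lemma \ref{lem_folded}, we may take $T''=\kappa'\times S^1$, for a boundary-parallel circle $\kappa'$ transverse to the dividing set. Inside $\kappa'$, each essential arc leaves exactly one essential piece, and all other pieces are boundary-parallel. So $T''$ bounds a folded cap $d''\cup R$. By uniqueness of $\kappa$, we have $\lambda\cup d''\cong d$ rel $T'$. Hence $(X'\cup\lambda)\cup d''\cong X$.

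Suppose instead that $\lambda\subset X'$. Then $\lambda\cup d$ is a collar of $T$ in $X$, and is tight. Observe that if a collar of $T$ in $X$ is $S^1$-invariant, then no dividing arc on its base annulus has both ends on $T$: an innermost such arc would give an unfolding bypass. By (C4), it follows that $\lambda\cup d$ contains no boundary-parallel convex torus with just two vertical dividing curves. So the dividing curves of $T''$ are vertical, and $\lambda\cup d$ is isotopic to an invariant structure.

By the same observation, $2k$ arcs run across its base annulus, and all other arcs have both ends on $T''$. Thus $\lambda\cup d\cup R$ is a folded cap, with $d''=\lambda\cup d$.
\end{proof}

Both pieces in lemma \ref{lem_alltori} are tight, and $X'$ embeds in $X$ rel $\partial Y$. By (C2), this proves the claims about tightness and bypasses in proposition \ref{prop_cap}.

\subsubsection{Standard tori}

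We next discuss two situations together. Let $W=W_0\cup_{T_0}R$ be either $Y=X\cup R$, or a folded cap $R'=d\cup R$. Write $\xi$ for its contact structure.

Let $E(W)$ be the space of all embedded co-oriented tori in the interior of $W$ which are isotopic to $T_0$. Call such a torus \emph{standard} if it is convex with exactly $2k$ dividing curves. The $\xi$-standard tori form an open subspace $E^{std}(W)$. Let $O(W)\subset\Xi(W)$ be the open set of structures for which $T_0$ is standard.

\begin{lem}[Moving the torus or moving the structure]
\label{lem_dictionary}
The inclusion $E^{std}(W)\to E(W)$ is an equivalence iff the inclusion $O(W)\to\Xi(W)$ is an equivalence.
\end{lem}

\begin{proof}
The maps $g\mapsto g(T_0)$ and $g\mapsto g^*\xi$ are surjective fibrations from $\Diff_0(W)$ to $E(W)$ and to $\Xi(W)$. The two subspaces have the same preimage. So each condition says that the inclusion of this preimage in $\Diff_0(W)$ is an equivalence.
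\end{proof}

\begin{lem}[Fixing a standard torus]
\label{lem_fixed}
Extension over $R$ is an equivalence from $\Xi(W_0)$ to the component of $\xi$ in $O(W)$.
\end{lem}

\begin{proof}
By (C3), this component fibres over a space equivalent to $S^1$. The component of $\xi$ in the fibre is $\Xi(W_0)\times\Xi(R)\simeq\Xi(W_0)$.

A generator of $\pi_1S^1$ acts on isotopy classes of structures on $R$ by sliding the endpoints of the dividing arcs two places around $\partial Q$. No nonzero power fixes the class of the cap. Indeed, by (C4), some nonzero power of the boundary Dehn twist would otherwise fix an essential arc of $Q$ rel endpoints. So the stabiliser of our component of the fibre is trivial, and the exact sequence of the fibration gives the result.
\end{proof}

\begin{lem}[Unfolding is a contractible choice]
\label{lem_unfold}
For every folded cap $R'$, the space $E^{std}(R')$ is contractible.
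\end{lem}

\begin{proof}
By lemma \ref{lem_folded}, every element of $O(R')$ can be joined in $O(R')$ to an invariant structure. Its dividing set is isotopic to that of $R'$, and meets $\kappa$ minimally. Any two such dividing sets are isotopic through dividing sets transverse to $\kappa$. So $O(R')$ is connected.

Lemma \ref{lem_fixed} now gives $O(R')\simeq\Xi(d)$, which is contractible, as is $\Xi(R')$. By lemma \ref{lem_dictionary}, $E^{std}(R')\simeq E(R')$, and this is contractible by (T3).
\end{proof}

\begin{proof}[Proof of proposition \ref{prop_cap}]
By lemmas \ref{lem_dictionary} and \ref{lem_fixed}, it remains to show that $E^{std}(Y)\to E(Y)$ is an equivalence.

Let $\overline Z$ be the space of pairs $(T',T'')$ of disjoint tori in $E(Y)$ which cobound a product on the cap side of $T'$. By isotopy extension and (T3), both projections $\overline Z\to E(Y)$ are fibrations with contractible fibres. Let $Z\subset\overline Z$ be the open set on which $T''$ is standard. The second projection gives an equivalence $Z\to E^{std}(Y)$.

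The first projection $Z\to E(Y)$ is a microfibration. To find its fibre over $T'$, which need not be convex, choose convex tori $T'_i$ on the cap side converging monotonically to $T'$. By lemma \ref{lem_alltori}, they bound an increasing sequence of folded caps $R'_i$. The fibre is the increasing union of the open sets $E^{std}(R'_i)$, and so is contractible by lemma \ref{lem_unfold}.

By (T2), the first projection is an equivalence. Hence so is $Z\to\overline Z$. Applying the second projection, so is $E^{std}(Y)\to E(Y)$.
\end{proof}

\subsection{The closed manifold}

\begin{proof}[Proof of theorem \ref{thm_closing}]
Take $X$ from proposition \ref{prop_mirror}, and cap its boundary tori one at a time. By proposition \ref{prop_cap}, each step preserves tightness and the homotopy type of $\Xi$, and creates no unfolding bypass on the remaining tori. We obtain a closed tight $(M,\xi)$ with $\Xi(N)\simeq\Xi(M,\xi)$.

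Suppose that $N$, and hence $N^+$, is irreducible. The surface $P\subset X$ is incompressible. Otherwise, put the boundary of a compressing disc in minimal position with respect to the dividing arcs; it crosses them at least eight times. Make the disc convex with Legendrian boundary. An outermost chord then gives a bypass along a nontrivial arc of $P$, contradicting rigidity.

It follows that $X$ is irreducible. Since $\chi(P)<0$, $X$ is not a solid torus, so its boundary tori are incompressible. The caps are also irreducible with incompressible boundary. Thus $M$ is Haken.

Suppose finally that $M$ is Seifert fibred. The caps are not interval bundles, so the gluing tori are isotopic to vertical ones, and $X$ is Seifert fibred. Since $\chi(P)<0$, the surface $P$ is isotopic to a horizontal one. Thus $N^+=X|P$ is a product from $P_0$ to $P_1$. In particular $N^+$, and hence $N$, is a handlebody. As $P$ is rigid, this product is isotopic to an invariant layer. So $\Xi(N)\simeq\Xi(N^+)$ is contractible.
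\end{proof}

\section{Main results and consequences}
\label{sec_main}

\subsection{Proof of main theorem}

\begin{proof}[Proof of theorem \ref{thm_main}]
By proposition \ref{prop_comb}, choose a network whose state complex is homotopy equivalent to $K$. Theorem \ref{thm_game} gives a handlebody $N\subset\R^3$ with $\Xi(N)\simeq K$, for which the map to plane fields is null-homotopic. By (T3) and the fibration (\ref{eqn_gray}), $\Cont(N,\xi_{std})\simeq\Omega K$. This proves (1).

If $K$ is not contractible, apply theorem \ref{thm_closing} to $N\subset S^3$. If $K$ is contractible, apply it instead to a cap $Q\times S^1$. The cap has contractible $\Xi$ and is not a handlebody. It lies in the invariant structure over the double of $Q$, which is tight because its dividing curves are essential \cite{Gi01}.

In either case, $M$ is Haken and not Seifert fibred, and $\Xi(M,\xi)\simeq K$. Again (T3) and (\ref{eqn_gray}) give the statement about contactomorphisms. The null-homotopy through plane fields extends by the fixed structure on the complement.
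\end{proof}

\begin{proof}[Proof of corollary \ref{cor_groups}]
Choose $K$ with the given fundamental group. Since $\Diff_0$ is contractible in both cases, the connecting homomorphism of (\ref{eqn_gray}) is an isomorphism
\[
\pi_1K\longrightarrow\pi_0(\Cont\cap\Diff_0).
\]
The target is the kernel of $\pi_0\Cont\to\pi_0\Diff$. For a handlebody, $\pi_0\Diff$ is trivial.
\end{proof}

\subsection{Consequences}
\label{sec_consequences}

Diffeomorphism groups of Haken manifolds behave very well. Several of their good properties have no contact analogue, even for tight structures.

\begin{cor}[Contact symmetry is wild]
Each of the following occurs on some closed, Haken, tight contact 3-manifold.
\begin{enumerate}
\item The contact mapping class group contains an infinite simple group, and so is not residually finite.
\item There are finitely many contactomorphisms, all smoothly isotopic to the identity, such that no algorithm decides whether a word in them is contact isotopic to the identity.
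\item For a given $n\geq2$, some contact mapping class of order $n$ has no representative of finite order.
\item The identity component of the contactomorphism group has nonzero homology in every degree, although that of the diffeomorphism group is contractible.
\end{enumerate}
\end{cor}

\begin{proof}
For (1) and (2), apply corollary \ref{cor_groups} to a finitely presented infinite simple group, and to a finitely presented group with unsolvable word problem.

For (3), apply it to $\Z/n$. Our manifold is aspherical, and its fundamental group has trivial centre, because it is Haken and not Seifert fibred. By Borel's theorem \cite{CR}, a periodic diffeomorphism homotopic to the identity is then the identity.

For (4), take $K=S^2$ in theorem \ref{thm_main}. The identity component is then equivalent to $\Omega S^2$.
\end{proof}

\section{Further considerations}
\label{sec_further}

\subsection{Contact categories}

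The two diagrams on a port, and the bypass between them, form the simplest nontrivial bounded contact category in the sense of \cite{Mat}. It is the ordered set $\{0<1\}$, and its nerve is an interval. The cube $[0,1]^J$ is the product of these intervals, and each ball selects the faces over which it is tight.

From this point of view, proposition \ref{prop_cube} says that these small pieces of the contact category of a disc already determine all families of contact structures on the glued manifold. Theorem \ref{thm_main} says that three chords at a time are enough to produce every finite homotopy type.

\subsection{What the construction does not give}

Our closed manifolds contain incompressible tori. Dehn twists along these tori, in the direction of the dividing curves, are contactomorphisms. This is why the closed case of corollary \ref{cor_groups} prescribes the smoothly trivial subgroup, and not the whole contact mapping class group. We have not proved theorem \ref{thm_main}(2) with $M$ hyperbolic. Nor do we claim that our closed examples are fillable or universally tight.

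\end{document}
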